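\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{a4,amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ps}[2]{\langle #1,#2\rangle}
\newcommand{\st}[2]{\medskip\noindent{\bf #1:} {\it #2}\medskip}
\newcommand{\df}{\medskip\noindent{\bf Definition:} }
\newcommand{\pf}{\noindent{\it Proof:} }
\newcommand{\step}[1]{\medskip\noindent{\it #1}}
\title{Integral points outside divisors in subgeneral position}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent{\bf Abstract:} Let $X$ be a projective variety of dimension $d$ over a number field (resp.\ over $\mathbb C$). Remove $r$ almost ample divisors, at most $\delta$ of which pass through any point. We show that integral points (resp.\ entire curves) on the complement are degenerate once $r\ge(1+o(1))\,\delta\sqrt{d/(2\ln d)}$. The previous bound was $d\delta$. The new bound, with its constant, is the limit of the Corvaja--Zannier method. For almost integral points we find the asymptotically optimal number of divisors.

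\section{Introduction}

Let $X$ be a projective variety of dimension $d\ge1$ over a number field $K$, let $D_1,\dots,D_r$ be effective divisors on $X$, and put $Y=X-D_1\cup\dots\cup D_r$. Suppose that no $\delta+1$ of the $D_i$ have a common point. We ask how large the ratio
$$\rho=r/\delta$$
must be for the integral points of $Y$ to be degenerate. For curves, Siegel's theorem shows that $\rho>2$ is enough. The same answer is expected in every dimension (\cite{Lev}, Conjectures 5.2A and 5.4A):

\medskip\noindent{\bf Conjecture (Levin):} If the $D_i$ are big and $r>2\delta$, then no set of $S$-integral points is Zariski dense in $Y$. If moreover the $D_i$ are ample, every such set is finite.\medskip

Building on work of Corvaja and Zannier \cite{CZ}, Levin proved this for $r>2d\delta$. Autissier (\cite{A1}, Theorem 1.1) reached $r\ge d\delta$ for $d\ge2$ and almost ample divisors that meet properly two by two. Smaller bounds are known under stronger hypotheses: when the whole family meets properly \cite{A2}, when the classes of the $D_i$ are proportional \cite{RW}, or when they span a group of small rank \cite{V3}. We prove the following (see Section 2 for the definitions).

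\st{Theorem 1.1}{For every $\eta>0$ there is an integer $d_0$ with the following property. Suppose that $d\ge d_0$, that the $D_i$ are almost ample, that no $\delta+1$ of them meet, and that
$$r\ge(1+\eta)\,\delta\sqrt{\frac{d}{2\ln d}}\ .$$
Then $Y$ is arithmetically quasi-hyperbolic. If the $D_i$ are ample, every $S$-integral set on $Y$ is finite.}

The divisors may have common components. For ample divisors in general position, we get finiteness with about $d^{3/2}/\sqrt{2\ln d}$ divisors, against $2d^2$ in Theorem 1.4 of \cite{HL}.

Theorem 1.1 is the case $\eps=0$ of a result on $\eps$-integral points, whose counting function is at most $\eps$ times their proximity function for each $D_i$. Put
$$\psi(y)=\max_{0\le s\le1}s(1-s+y)=\begin{cases}(1+y)^2/4&\text{if }0\le y\le1,\\ y&\text{if }y\ge1.\end{cases}$$

\st{Theorem 1.2}{For every $\eta>0$ there is a real number $\rho_0(\eta)$ with the following property. Let $\eps\in[0,1]$. Suppose that the $D_i$ are almost ample, that no $\delta+1$ of them meet, and that
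\begin{equation}\label{H}
\rho\ge\rho_0(\eta)\qquad\text{and}\qquad\rho^2\ln\rho\ge(1+\eta)\,d\,\psi(\eps\rho).
\end{equation}
Then there is a closed subset $Z\ne X$ such that, for every finite extension $K'$ of $K$, every $\eps$-integral subset of $Y(K')$ has only finitely many points outside $Z$. If the $D_i$ are ample, one can take $Z=\emptyset$.}

In particular, $r\ge c\,\delta\sqrt{d/\ln d}$ suffices for integral points in every dimension $d\ge2$, with an absolute constant $c$. Our $\rho_0$ is large, so the bound of \cite{A1} remains better in small dimension.

For $\sqrt{(\ln d)/d}\le\eps\le1$, condition (\ref{H}) holds once $r\ge(1+o(1))\,\eps d\delta/\ln(\eps d)$. This is asymptotically optimal as $d$ and $\delta/d$ tend to infinity:

\st{Theorem 1.3}{Let $\delta>d\ge2$ and $k\ge2$ be integers with $k(k^{1/d}-1)<\eps$. There are a smooth projective variety over $\mathbb Q$ of dimension $d$ and $k(\delta-d)$ ample effective divisors on it, no $\delta+1$ of which meet, whose complement contains a Zariski dense $\eps$-integral set.}

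We do not prove Levin's conjecture. We show instead that the method cannot prove it. For a valuation $\nu$ and a finite-dimensional space $W$ of rational functions, let $\nu(W)$ be the maximum of $\sum_{f\in\mathcal B}\nu(f)$ over the bases $\mathcal B$ of $W$. Take a divisor whose support is $X-Y$. Whenever the criterion of \cite{A1} (Theorem 3.3) or the birational criterion of Ru and Vojta \cite{RV} applies to it, there is a space $W\subset\mathcal O(Y)$ with $\nu(W)>0$ for every $\nu$ centred outside $Y$.

\st{Theorem 1.4}{For arbitrarily large $d$, there are a projective variety $X$ over $\Qb$ of dimension $d$ and almost ample effective divisors $D_1,\dots,D_r$, no $\delta+1$ of which meet, with $r\ge(1-o(1))\,\delta\sqrt{d/(2\ln d)}$ and the following property. There are valuations $\nu_1,\dots,\nu_k$ centred outside $Y$ such that $\sum_u\nu_u(W)\le0$ for every finite-dimensional $W\subset\mathcal O(Y)$.}

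So even the constant in Theorem 1.1 is the best that these criteria allow. Theorem 1.4 says nothing against the conjecture itself.

The arithmetic input for Theorem 1.2 is Vojta's form \cite{V1} of the subspace theorem, used as in \cite{CZ,Lev,A1}. Like Evertse and Ferretti \cite{EF}, we work with bases of monomials. The new ingredient is Theorem 2.1. To find functions that are small at a place, we multiply by a monomial that is large there, expand the product in a larger space, and divide back. A random choice of the space lets its dimension grow by a factor of almost $\rho$ in this operation. This is the source of the factor $\ln\rho$ in (\ref{H}).

The same argument applies to entire curves:

\st{Theorem 1.5}{Let $X$ be a complex projective variety of dimension $d$ and let $D_1,\dots,D_r$ be almost ample effective divisors, no $\delta+1$ of which meet. Let $\eps\in[0,1]$ and assume (\ref{H}). Then all $\eps$-integral entire curves lie in one closed subset $Z\ne X$. In particular, $Y$ is Brody quasi-hyperbolic under the numerical hypotheses of Theorem 1.1.}

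\section{Definitions and statements}

\subsection{Geometry}

Varieties are geometrically integral over a field of characteristic zero, and divisors are Cartier. A divisor is {\bf free} if it has no base point, and {\bf almost ample} if it is big and has a free positive multiple. Replacing each $D_i$ by a multiple does not affect Theorems 1.2 and 1.5. Until the end of Section 4, we therefore assume that the $D_i$ are effective, free and big, and that no $\delta+1$ of them meet.

For $x\in\R_+^r$ put $|x|=\sum x_i$, and let $x^I$ be the vector equal to $x$ on $I$ and to $0$ elsewhere. Put $\one=(1,\dots,1)$. Inequalities, maxima and integer parts of vectors are taken coordinatewise.

Regard $U_i=\Gamma(X,D_i)$ as a space of regular functions on $Y$, and fix a basis $\mathcal U_i$ containing $1$. A {\bf monomial} is a product of elements of these bases. For $\alpha\in\mathbb N^r$, let $U^\alpha=\prod U_i^{\alpha_i}$ be the span of the monomials with $\alpha_i$ factors from $\mathcal U_i$. Fix the integer $C\ge1$ given by Lemma 4.1. For $\alpha\in\R_+^r$ and a nonempty bounded set $Q\subset\R^r_+$, put
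$$W(\alpha)=U^{C\one+\lfloor\alpha\rfloor},\qquad W(Q)=\sum_{\alpha\in Q}W(\alpha).$$
The space $W(\alpha)$ increases with $\alpha$ and contains $U_1$.

\df A {\bf profile} is a pair $\sigma=(a,g)$, where $a\in\R_+^r$ has at most $\delta$ nonzero coordinates and $g\in\prod_i\mathcal U_i$. For $x\in\R_+^r$ we write $g^x=\prod g_i^{\lfloor x_i\rfloor}$, so that $g^xW(\alpha)\subset W(\alpha+x)$.

\df Given $B>0$, let $\mathcal W_B$ be the finite set of spaces $W(Q)$ with $Q\subset[0,B]^r$. For $W\in\mathcal W_B$ and $f\in W$, put
$$\omega_\sigma(f)=\inf_{x,Q}\ \sup_{\alpha\in Q}\ps{a}{\alpha-x},\qquad \omega_\sigma(W)=\inf_{\mathcal B}\sum_{f\in\mathcal B}\omega_\sigma(f).$$
The first infimum is over the $x\in[0,B]^r$ and $Q\subset[0,B]^r$ such that $g^xf\in W(Q)$. The second is over the bases of $W$. Both quantities are positively homogeneous in $a$.

\medskip The following result is proved in Section 4.

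\st{Theorem 2.1}{Let $\eps\in[0,1]$ and assume (\ref{H}). Let $\mathcal H\subset(0,\infty)^r$ be compact and let $M_0>0$. There is $B>0$ with the following property. For every finite family of profiles $\sigma_v=(a_v,g_v)$ with $m=\sum_va_v\in\mathcal H$, there are $n\in[0,B]^r$ and $Q\subset\prod[0,n_i]$ such that $W=W(Q)$ satisfies
$$\frac1{\dim W}\sum_v\omega_{\sigma_v}(W)+\eps\ps nm\le-M_0 .$$}

\subsection{Hyperbolicity}

Absolute values are normalized so that the product formula holds and heights are absolute. The functions $\lambda_{i,v}(P)=\ln\max_{u\in\mathcal U_i}|u(P)|_v\ge0$ are Weil functions for $D_i$. For a finite set $S$ of places of $K'$ containing the archimedean ones, put
$$m_S(D_i,P)=\sum_{v\in S}\lambda_{i,v}(P),\qquad N_S(D_i,P)=\sum_{v\notin S}\lambda_{i,v}(P).$$
Their sum is the height ${\rm h}_{D_i}(P)$.

\df A set $\mathcal E\subset Y(K')$ is {\bf $\eps$-integral} if, for some $S$, we have $N_S(D_i,P)\le\eps\,m_S(D_i,P)+O(1)$ on $\mathcal E$ for every $i$. Sets of $S$-integral points are $0$-integral.

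\df An entire curve is a nonconstant holomorphic map $\varphi:\mathbb C\to X(\mathbb C)$. It is {\bf $\eps$-integral} if it meets $Y$ and its Nevanlinna functions satisfy $N_\varphi(D_i,t)\le\eps\,m_\varphi(D_i,t)+O(1)$ for every $i$, on a common set of radii $t$ of infinite measure.

\df The variety $Y$ is {\bf arithmetically quasi-hyperbolic} if one proper closed subset contains all but finitely many points of each $S$-integral set, for all $K'$ and $S$. It is {\bf Brody quasi-hyperbolic} if one proper closed subset contains every entire curve in $Y$.

\medskip Since $\psi(0)=1/4$, the hypothesis of Theorem 1.1 implies (\ref{H}) with $\eps=0$ when $d$ is large. So Theorem 1.1 follows from Theorem 1.2.

\section{Proof of Theorems 1.2 and 1.5}

\subsection{Preliminaries}

Since the $D_i$ are big, there is an integer $c_0$ such that each $c_0D_i-D_j$ has a nonzero section. Let $Z_0\ne X$ be a closed set containing the $D_i$ and the zeros of these sections, outside which the morphism defined by $U_1$ has finite fibres. Apply Theorem 2.1 with
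$$\mathcal H=\{m\in\R_+^r:\ |m|=1,\ m_j\le3c_0m_i\text{ for all }i,j\},\qquad M_0=2C+2 .$$
This fixes $B$.

Let $W\in\mathcal W_B$ have dimension $q$. Choose a basis of $W$, let $\|W(P)\|_v$ be the largest absolute value of its elements at $P$, and let ${\rm h}_W$ be the associated height. The subspaces $\{f\in W:g^xf\in W(Q)\}$ that occur in the definition of $\omega$ are finite in number. Choose a basis of each, and let $\mathcal F_W$ be the union of these bases. Put
$$\Lambda_{W,v}(P)=\max_{\mathcal B\subset\mathcal F_W}\sum_{f\in\mathcal B}\ln\frac{\|W(P)\|_v}{|f(P)|_v},$$
where $\mathcal B$ runs over the bases of $W$ contained in $\mathcal F_W$. The morphism $Y\to\mathbb P(W)$ has finite fibres outside $Z_0$. So Vojta's versions of the theorems of Schmidt \cite{V1} and Cartan \cite{V2} give the following.

\st{Proposition 3.1}{Let $\eps'>0$. There is a closed set $Z\ne X$ containing $Z_0$ such that the following hold for every $W\in\mathcal W_B$.

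(a) Over $K$: for all $K'$ and $S$, all but finitely many $P\in(X-Z)(K')$ satisfy $\sum_{v\in S}\Lambda_{W,v}(P)\le(q+\eps'){\rm h}_W(P)$.

(b) Over $\mathbb C$: for an entire curve $\varphi$ not contained in $Z$, the mean of $\Lambda_W\circ\varphi$ on $|z|=t$ is at most $(q+\eps'){\rm T}_W(t)$ outside a set of radii of finite measure. Here ${\rm T}_W$ is the characteristic function of the induced curve in $\mathbb P(W)$.}

We take $\eps'=1/(4B+4C)$. To a point $P$ of $Y$ and a place $v$ we attach a profile $\sigma=(a,g)$. We choose $g_i\in\mathcal U_i$ with $\ln|g_i(P)|_v=\lambda_{i,v}(P)$. We obtain $a$ from $(\lambda_{i,v}(P))_i$ by keeping the $\delta$ largest coordinates. As no $\delta+1$ divisors meet, $a_i=\lambda_{i,v}(P)+O(1)$ for all $i$.

\st{Lemma 3.2}{We have $\Lambda_{W,v}(P)\ge q\ln\|W(P)\|_v-\omega_\sigma(W)-(C+1)q|a|-O(1)$, where the $O(1)$ does not depend on $P$.}

\pf Take a basis of $W$ and, for each element $f$ of it, a pair $(x,Q)$ with $g^xf\in W(Q)$. By the exchange lemma, we can replace the elements in turn by elements of $\mathcal F_W$, keeping the same pairs. Each $g^xf$ is then one of finitely many fixed combinations of monomials from the $W(\alpha)$, $\alpha\in Q$. Hence
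$$\ln|f(P)|_v\le\sup_{\alpha\in Q}\ps a{\alpha+C\one}-\ps a{\lfloor x\rfloor}+O(1).$$
Sum over the basis and take the infimum. $\square$

\subsection{Arithmetic case}

Let $\mathcal E$ be $\eps$-integral and let $P\in\mathcal E-Z$. Let $\sigma_v=(a_v,g_v)$, $v\in S$, be its profiles, and put $m=\sum a_v$. Then
$$m_i\le{\rm h}_{D_i}(P)\le2m_i+O(1),\qquad{\rm h}_{D_j}(P)\le c_0{\rm h}_{D_i}(P)+O(1).$$
By Northcott's theorem it suffices to bound $|m|$. If $|m|$ is large, then $m/|m|\in\mathcal H$. By homogeneity, Theorem 2.1 gives $n$ and $W$ with
$$\frac1q\sum_{v\in S}\omega_{\sigma_v}(W)+\eps\ps nm\le-(2C+2)|m| .$$
Since $W\subset W(n)$ and $\mathcal E$ is $\eps$-integral,
$$\sum_{v\notin S}\ln\|W(P)\|_v\le\eps\ps{n+C\one}m+O(1),\qquad{\rm h}_W(P)\le2(B+C)|m|+O(1).$$
Lemma 3.2 now yields
\begin{equation}\label{viol}
\sum_{v\in S}\Lambda_{W,v}(P)\ge q\,{\rm h}_W(P)+|m|-O(1).
\end{equation}
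By Proposition 3.1, $|m|\le|m|/2+O(1)$ for all but finitely many $P$. This proves the first assertion of Theorem 1.2.

Suppose the $D_i$ are ample. Take a geometric component of $Z$ of positive dimension that meets $Y$. Over a finite extension of $K$, the restrictions of the $D_i$ to it satisfy the hypotheses, with the same $\rho$ and a smaller $d$. Induction on the dimension gives the second assertion. $\square$

\subsection{Analytic case}

Suppose that an $\eps$-integral entire curve $\varphi$ is not contained in $Z$. Take a radius $t$ in the set where the defining inequalities hold, such that $\varphi$ maps the circle $|z|=t$ into $Y$. Attach profiles to the points of this circle, breaking ties by a fixed rule.

The vector $(a,(\omega_\sigma(W))_{W\in\mathcal W_B})$ is a bounded measurable function on the circle. Its mean is therefore a convex combination of finitely many of its values. So Theorem 2.1 holds with means in place of sums.

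Let $m$ be the mean of $a$. As before, $|m|\to\infty$ with $t$, and $m/|m|\in\mathcal H$ for large $t$. The poles of $f\circ\varphi$, for $f\in W(n)$, are bounded by $\sum(n_i+C)\varphi^*D_i$. The computation leading to (\ref{viol}) thus shows that, for some $W\in\mathcal W_B$, the mean of $\Lambda_W\circ\varphi$ is at least $q{\rm T}_W(t)+|m|-O(1)$, while ${\rm T}_W(t)\le2(B+C)|m|+O(1)$. This holds on a set of radii of infinite measure, which contradicts Proposition 3.1. Theorem 1.5 follows. $\square$

\section{Proof of Theorem 2.1}

\st{Lemma 4.1}{There is an integer $C\ge1$ such that $W(\alpha)=\sum_{\#I\le\delta}W(\alpha^I)$ for all $\alpha\in\R_+^r$.}

\pf Let $J$ be a set of $\delta+1$ indices. The coordinates $1\in U_j$, $j\in J$, have no common zero on the image of $X$ in $\prod_{j\in J}\mathbb P(U_j)$. By the Nullstellensatz, the ideal that they generate in the multihomogeneous coordinate ring contains the $C$-th power of the irrelevant ideal. We choose one $C$ for all $J$.

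Hence, if $\beta\in\mathbb N^r$ has $\delta+1$ coordinates $\ge C$, then $U^\beta$ is a sum of spaces $U^{\beta'}$ with $\beta'\le\beta$ and $\beta'\ne\beta$. Start from $\beta=C\one+\lfloor\alpha\rfloor$ and iterate. $\square$

\medskip We now prove Theorem 2.1. We may assume $\eta\le1$ and $a_v\ne0$ for all $v$. Fix an integer $\kappa\ge5$, depending only on $\eta$, such that
\begin{equation}\label{kappa}
(1+1/\kappa)(1+4/\kappa)\le(1+\eta/2)(1-4/\kappa).
\end{equation}
Put
$$\lambda=\frac{1+\eta/2}{1+\eta}\ln\rho,\qquad G=(1+\eta/2)\,\delta\,\psi(\eps\rho).$$
Since $\psi(y)\ge(1+y)/4$, we have $\delta+\eps r\le4G$. We assume $\rho\ge6\kappa^4$.

\step{Step 1: normalization.} Let $M$ be a large real number. We measure the $i$-th exponent in units of $M/m_i$, divide $a_{v,i}$ by $m_i$, and divide $\omega_v=\omega_{\sigma_v}$ by $M$. From now on, therefore, $\sum_va_v=\one$. It suffices to find $n$ and $W$ with
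\begin{equation}\label{goal}
\Delta:=\frac1{\dim W}\sum_v\omega_v(W)+\eps|n|\le-\frac G{2\kappa}.
\end{equation}
All exponent vectors below lie in a box $[0,B_0]^r$, with $B_0$ depending only on $r$, $\delta$ and $\eta$. We shall choose $M\ge8\kappa M_0$ independently of the profiles. Then $B=MB_0/\min_{m\in\mathcal H,\,i}m_i$ has the required property.

Let $L=\sum D_i/m_i$ and $\gamma_i=d\,(L^{d-1}D_i)/(m_iL^d)$, so that $\sum\gamma_i=d$. When all the $\beta_i$ are large, $\dim U^\beta$ is given by the Hilbert polynomial of the image of $X$ in $\prod\mathbb P(U_i)$. Its leading form is a positive multiple of $(\sum\beta_iD_i)^d$. For $E$ nef, the Khovanskii--Teissier inequalities (\cite{Laz}, \S1.6) give
$$(L+E)^d\le L^d\Bigl(1+\frac{L^{d-1}E}{L^d}\Bigr)^d .$$
So for $M$ large, uniformly in $m\in\mathcal H$ and $x\in[0,B_0]^r$,
\begin{equation}\label{vol}
\dim W(\one+x)\le1.05\,e^{\ps\gamma x}\dim W(\one).
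\end{equation}

Put $\theta_i=\min(1/\gamma_i,2r/d)$. The inequality $\min(1/u,2)\ge2-u$, applied to $u=r\gamma_i/d$, gives $|\theta|\ge r^2/d$. Put $\xi=G\theta/|\theta|$. By (\ref{H}),
\begin{equation}\label{xi}
|\xi|=G,\qquad0<\xi_i\le2G/r,\qquad\gamma_i\xi_i\le\lambda/\delta .
\end{equation}
Finally put $G_v=\ps{a_v}\xi$ and $b_v=\max_ia_{v,i}\xi_i$. Note that $\sum G_v=G$.

We use the following remark twice. Suppose that, for each $p\le\dim W$, there is a subspace of $W$ of dimension $\ge p$ on which $\omega_v\le c_p$. Then $\omega_v(W)\le\sum c_p$, because we can choose the $p$-th vector of a basis in the $p$-th subspace.

\step{Step 2: the case of concentrated profiles.} Take $n=\one$, $W=W(\one)$ and $q=\dim W$. By Lemma 4.1, $W$ has a basis in which each element lies in some $W(\one^I)$ with $\#I\le\delta$. Fix $v$, and order this basis so that the numbers $\ps{a_v}{\one^I}$ are $t_1\le\dots\le t_q$.

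Choose $i$ with $a_{v,i}\xi_i=b_v$ and put $x=\frac\delta{3\lambda}\xi^{\{i\}}$. By (\ref{vol}) and (\ref{xi}), $\dim W(\one+x)\le3q/2$. So $W\cap g_v^xW$ has codimension $R\le q/2$ in $W$. For $p\le q-R$, consider the $f\in W$ such that $g_v^xf$ lies in the span of the first $p+R$ basis elements. They form a space of dimension $\ge p$, on which $\omega_v\le t_{p+R}-\delta b_v/(3\lambda)$. For $p>q-R$ we take $c_p=t_p$. Thus
$$\omega_v(W)\le2\sum_pt_p-\frac{q\delta b_v}{6\lambda}.$$
Summing over $v$ gives $\Delta\le2\delta+\eps r-\frac\delta{6\lambda}\sum b_v$, and $2\delta+\eps r\le8G$. So (\ref{goal}) holds unless
\begin{equation}\label{flat}
\sum_vb_v\le54\lambda G/\delta .
\end{equation}
We assume (\ref{flat}) from now on.

\step{Step 3: a family of spaces.} A {\bf level} is an integer $l\in\{0,\dots,\kappa\}$. Put $s_l=1$ if $l=0$ or $\eps\rho>\kappa$, and $s_l=1-(l-1)/\kappa$ otherwise. Then $1/\kappa\le s_l\le1$. In each case the definition of $\psi$ gives $s_l(l/\kappa+\eps\rho)\le(1+4/\kappa)\psi(\eps\rho)$. By (\ref{kappa}),
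\begin{equation}\label{level}
(1+1/\kappa)(l\delta/\kappa+\eps r)\le(1-4/\kappa)\,G/s_l .
\end{equation}

Call a pair $(l,v)$ {\bf narrow} if there is $u\in[0,1]^r$, supported in the support of $a_v$, such that
$$|u|\le s_l\delta\qquad\text{and}\qquad\sum_iu_ia_{v,i}\xi_i\ge(1-1/\kappa)G_v .$$
In that case fix such a $u$. Otherwise call the pair {\bf wide}. If $s_l=1$, the pair is narrow.

A {\bf mark} is a triple $\tau=(l,v,j)$ with $j\in\{1,\dots,\kappa^3\}$. We give it a vector $x_\tau$ and a weight $z_\tau>0$:
$$\begin{array}{lll}
\text{narrow case:}&x_\tau=(u_i\xi_i/s_l)_i,&z_\tau=(\ln\rho)\,\delta b_v/G;\\[3pt]
\text{wide case:}&x_\tau=2\kappa^2\xi^{\operatorname{supp}a_v},&z_\tau=\rho^{-2\kappa^2}G_v/G .
\end{array}$$
In both cases $x_\tau\le2\kappa^2\xi$, and $x_\tau$ has at most $\delta$ nonzero coordinates. By (\ref{xi}), $\ps\gamma{x_\tau}$ is at most $\lambda$ in the narrow case and at most $2\kappa^2\lambda$ in the wide case.

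Let $T$ be any set of marks, of any levels. Put $x_T=\max_{\tau\in T}x_\tau$, with $x_\emptyset=0$. Let $J_T$ be the support of $x_T$, and put $\bar x_T=2\kappa^2\xi^{J_T}$. Then
\begin{equation}\label{old}
x_T\le\bar x_T,\qquad|\bar x_T|\le4\kappa^2G\,\#T/\rho .
\end{equation}
For each level $l$, define
$$Q_{l,T}=\bigl\{\alpha\in[0,1]^r:\ |\alpha|\le l\delta/\kappa,\ \ \ps{a_v}\alpha\le jG_v/\kappa\text{ for all }(l',v,j)\in T\bigr\},$$
$$W_{l,T}=W(Q_{l,T}+x_T),\qquad q_{l,T}=\dim W_{l,T}.$$
By Lemma 4.1, $W_{\kappa,\emptyset}=W(\one)$. The same lemma lets us fix a basis $\mathcal B_{l,T}$ of $W_{l,T}$ and give each element a {\bf label} $(\alpha,I)$. Here $\#I\le\delta$, the vector $\alpha\in Q_{l,T}$ is supported in $I$, and the element lies in $W(\alpha+x_T^I)$.

Let $\Delta_{l,T}$ be the value of $\Delta$ for $W=W_{l,T}$ and $n=\one+\bar x_T$.

\step{Step 4: an upper bound for $\Delta_{l,T}$.} Fix $l$ and $T$, and write $q=q_{l,T}$. Let $\tau=(l,v,j)$ be a mark of level $l$. Put $T'=T\cup\{\tau\}$, let $x'$ be the part of $x_\tau$ outside $J_T$, and put $O_v=\ps{a_v}{\bar x_T}$. Then
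$$x_T+x'\le x_{T'}\le\bar x_T+x',\qquad\ps{a_v}{x'}\ge\ps{a_v}{x_\tau}-O_v .$$
Call an element of $\mathcal B_{l,T'}$ with label $(\alpha,I)$ {\bf bad} for $(T,\tau)$ if
\begin{equation}\label{bad}
\ps{a_v}{(x')^I}>\ps{a_v}{x_\tau}-(1-2/\kappa)\,G_v/s_l .
\end{equation}
Let $R_{T,\tau}$ be the number of bad elements. The right side of (\ref{bad}) is at least $G_v/(\kappa s_l)$. If $\tau\in T$, then $x'=0$, so $R_{T,\tau}=0$. An element that is not bad satisfies
\begin{equation}\label{good}
\ps{a_v}{\alpha+x_{T'}^I-x'}\le jG_v/\kappa+2O_v-(1-2/\kappa)\,G_v/s_l .
\end{equation}

Now fix $v$. Order $\mathcal B_{l,T}$ so that the numbers $\ps{a_v}\alpha$ are $t_1\le\dots\le t_q$. Let $P$ be the number of $p$ with $t_p\le\kappa^2G_v$. Put
$$R=\min\Bigl(P,\sum_jR_{T,(l,v,j)}\Bigr),\qquad\Gamma=(1-3/\kappa)\,G_v/s_l\le\kappa G_v .$$
Let $1\le p\le P-R$. Take the least $j\ge1$ with $t_{p+R}\le jG_v/\kappa$, and put $\tau=(l,v,j)$. Let $A$ be the span of the first $p+R$ elements of $\mathcal B_{l,T}$. Their vectors $\alpha$ lie in $Q_{l,T'}$, so $g_v^{x'}A\subset W_{l,T'}$. Consider the $f\in A$ such that $g_v^{x'}f$ involves no bad element of $\mathcal B_{l,T'}$. They form a space of dimension $\ge p$. By (\ref{good}), on this space
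$$\omega_v\le t_{p+R}+2O_v-\Gamma .$$
For $p>P-R$ we use the span of the first $p$ elements, on which $\omega_v\le t_p+O_v$. Adding these bounds gives
$$\omega_v(W_{l,T})\le\sum_pt_p+R\kappa^2G_v+2qO_v-(P-R)\Gamma .$$
Since $(q-P)\kappa^2G_v\le\sum t_p$, it follows that
$$\omega_v(W_{l,T})\le(1+1/\kappa)\sum_pt_p-q\Gamma+2\kappa^2RG_v+2qO_v .$$

We sum over $v$. As $\sum a_v=\one$, the $t_p$ add up to at most $ql\delta/\kappa$, and the $O_v$ add up to $|\bar x_T|$. Also $\eps|n|\le\eps r+|\bar x_T|$. Using (\ref{level}) and (\ref{old}), we obtain
\begin{equation}\label{main}
\frac{\Delta_{l,T}}G\le-\frac1\kappa+\frac{12\kappa^2\,\#T}\rho+2\kappa^2E_{l,T},\qquad E_{l,T}=\frac1{q_{l,T}}\sum_{\tau=(l,v,j)\notin T}\frac{G_v}GR_{T,\tau}.
\end{equation}

\step{Step 5: averaging.} Put
$$w_{l,T}=\rho^{-3\kappa^2l}\prod_{\tau\in T}z_\tau,\qquad\Xi=\sum_{l,T}w_{l,T}\,q_{l,T}.$$
Choose $(l,T)$ with probability $w_{l,T}q_{l,T}/\Xi$, and write $\mathbb E$ for the expectation.

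The term $(\kappa,\emptyset)$ gives $\Xi\ge\rho^{-3\kappa^3}\dim W(\one)$. Since $W_{l,T}\subset W(\one+x_T)$, inequality (\ref{vol}) gives
$$\mathbb E\,e^{\#T}\le2(\kappa+1)\rho^{3\kappa^3}\prod_\tau\bigl(1+z_\tau e^{1+\ps\gamma{x_\tau}}\bigr).$$
By (\ref{flat}), we have $\sum_\tau z_\tau e^{\ps\gamma{x_\tau}}\le(\kappa+1)\kappa^3(54\lambda e^\lambda\ln\rho+1)$. Jensen's inequality then yields
\begin{equation}\label{size}
\mathbb E\,\#T=O(e^\lambda\ln^2\rho)=o(\rho),
\end{equation}
with constants depending only on $\eta$.

To bound $\mathbb E\,E_{l,T}$, we sum over $T'=T\cup\{\tau\}$ instead of $T$. This is the discrete form of the Mecke formula for point processes:
$$\mathbb E\,E_{l,T}=\frac1\Xi\sum_{l,T'}w_{l,T'}\sum_{\tau=(l,v,j)\in T'}\frac{G_v}{Gz_\tau}R_{T'-\{\tau\},\tau}.$$

\underline{Narrow marks.} Here $a_{v,i}x'_i\le b_v/s_l$. So (\ref{bad}) forces $G_v\le\kappa b_v\,\#(I\cap\operatorname{supp}x')$, that is,
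$$\frac{G_v}{Gz_\tau}\le\frac\kappa{\delta\ln\rho}\,\#(I\cap\operatorname{supp}x').$$
For fixed $T'$, the sets $\operatorname{supp}x'$ attached to different $\tau\in T'$ are disjoint. As $\#I\le\delta$, each element of $\mathcal B_{l,T'}$ contributes at most $\kappa/\ln\rho$ to the inner sum. So the narrow marks contribute at most $\kappa/\ln\rho$ to $\mathbb E\,E_{l,T}$.

\underline{Wide marks.} Here $s_l<1$, so $l\ge2$ and $\eps\rho\le\kappa$. Hence $\xi_i\le2G/r\le3\kappa/\rho\le1/(2\kappa^3)$. Take an element of $\mathcal B_{l,T'}$ whose label has $|\alpha|>(l-1)\delta/\kappa$. The vector $\one^I-\alpha$ lies in $[0,1]^r$ and has sum at most $s_l\delta$. Since $(l,v)$ is wide and $\ps{a_v}\alpha\le\kappa^2G_v$, we get
$$\ps{a_v}{\xi^I}\le\Bigl(1-\frac1\kappa\Bigr)G_v+\frac{\kappa^2G_v}{2\kappa^3}=\Bigl(1-\frac1{2\kappa}\Bigr)G_v .$$
Thus $\ps{a_v}{(x')^I}\le\ps{a_v}{x_\tau}-\kappa G_v$, and the element is not bad. All bad elements therefore lie in $W_{l-1,T'}$, so there are at most $q_{l-1,T'}$ of them. The wide marks contribute at most
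$$\frac1\Xi\sum_{l\ge1,\,T'}\rho^{2\kappa^2}\,\#T'\;w_{l,T'}\,q_{l-1,T'}\le\rho^{-\kappa^2}\,\mathbb E\,\#T .$$

Together with (\ref{main}) and (\ref{size}), these bounds give $\mathbb E\,\Delta_{l,T}\le-G/(2\kappa)$ as soon as $\rho$ exceeds a number $\rho_0(\eta)$. So some pair $(l,T)$ satisfies (\ref{goal}). $\square$

\section{Optimality}

\subsection{Preliminaries}

Both constructions use the same integers. Fix $k\ge2$, distinct primes $p_1,\dots,p_k$, and positive integers $w_1<\dots<w_{n+1}$ with $w_{n+1}\ge kw_1$.

Let $\ell$ be a large integer. For $1\le u\le k$, choose a power $y_u$ of $p_u$ with $\ell\le\ln y_u\le\ell+\sqrt\ell$. Put $y_0=y_1\cdots y_k$. Choose one of the $\ell$ integers $t\in(k,k+\ell y_0^{w_1}]$ such that $t\equiv u\pmod{y_u^{w_1}}$ for $1\le u\le k$. Put $A_u=t-u$ for these $u$, and $A_0=A_1\cdots A_k$.

For $0\le u\le k$, the integer $A_u$ is a positive multiple of $y_u^{w_1}$, and it is at most $y_u^{w_{n+1}}e^{o(\ell)}$. Cutting its expansion in base $y_u$ into blocks gives
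\begin{equation}\label{dig}
A_u=z_{u1}+\dots+z_{un},\qquad y_u^{w_j}\mid z_{uj},\qquad|z_{uj}|\le y_u^{w_{j+1}}e^{o(\ell)} .
\end{equation}
These properties persist if we move $c\,y_u^{w_{j+1}}$ from $z_{u,j+1}$ to $z_{uj}$, for an integer $0\le c<\ell$.

So $y_1,\dots,y_k$, $t$ and the partial sums $z_{u1}+\dots+z_{uj}$ with $j<n$ can be chosen one after another, each in a number of ways that tends to infinity with $\ell$. Hence a nonzero polynomial in these quantities cannot vanish on all the choices once $\ell$ is large. This gives the Zariski density needed below.

\subsection{Proof of Theorem 1.3}

Take $n=d$ and $\eps'$ with $k(k^{1/d}-1)<\eps'<\eps$. We can choose the $w_j$ so that $w_{j+1}\le(1+\eps'/k)w_j$. Let $w$ be a common multiple of them. The variety
$$(t-1)\cdots(t-k)=z_1+\dots+z_d$$
is an affine space of dimension $d$. The points $P=(t,z_{01},\dots,z_{0d})$ are Zariski dense in it.

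Let $X$ be a smooth projective model on which $t$ and $\phi=(1:z_1^{w/w_1}:\dots:z_d^{w/w_d})$ define morphisms, and on which $E=\phi^{-1}(1:0:\dots:0)$ is a Cartier divisor. Put $H=\phi^*\mathcal O(1)$. Then $H-E$ is free.

The $z_j$ vanish on $E$. So $E$ is a sum of disjoint divisors $E_1,\dots,E_k$, with $t=u$ on the support of $E_u$. The divisor $L_u=H-E+E_u$ is nef. Indeed it has degree $0$ on curves in $E_u$, and both $H-E$ and $E_u$ have degree $\ge0$ on other curves.

Let $A$ be very ample and let $b$ be a large integer. For each $u$, take $\delta-d$ divisors
$$D=bE_u+F,\qquad F\text{ general in the very ample system }|b(H-E)+A| .$$
They are ample, since $D\sim bL_u+A$. A point lies on at most one $E_u$ and on at most $d$ of the divisors $F$. So it lies on at most $\delta$ of the divisors $D$.

Let $S=\{\infty,p_1,\dots,p_k\}$. We keep the points $P$ that lie in a suitable dense open subset of $X$, so that ${\rm h}_A(P)=O(\ell)$. By (\ref{dig}),
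$${\rm h}_H(P)\le w(k+\eps')\ell+o(\ell).$$
Also by (\ref{dig}), the Weil function of $E$ at $p_u$ is at least $w\ell-O(1)$. Since $t$ tends to $u$ at $p_u$, the Weil functions of the other $E_{u'}$ are bounded there. Hence $m_S(E_u,P)\ge w\ell-O(1)$ for all $u$. As $L_u=H-\sum_{u'\ne u}E_{u'}$, we get ${\rm h}_{L_u}(P)\le w(1+\eps')\ell+o(\ell)$. So each divisor $D$ satisfies
$$m_S(D,P)\ge bw\ell-O(1),\qquad{\rm h}_D(P)\le bw(1+\eps')\ell+{\rm h}_A(P)+o(\ell).$$
If $b$ is large, then $N_S(D,P)\le\eps\,m_S(D,P)$ for all large $\ell$. $\square$

\subsection{Proof of Theorem 1.4}

Let $n$ be the least integer with $(1+1/k)^n\ge k$, and put $w_j=k^{n+1-j}(k+1)^{j-1}$. Then $w_{j+1}-w_j=w_{j+1}/(k+1)$. In what follows $u$ and $u'$ run from $1$ to $k$. Consider the ring
$$\mathcal A=\Qb[t,y_u^{\pm1},z_{uj}]\big/\bigl(t-u-\textstyle\sum_jz_{uj}\bigr)_u$$
and its fraction field $\mathcal K$. Its dimension is $d=kn+1\sim k^2\ln k$. The points $P$ of Section 5.1 are Zariski dense in $\operatorname{Spec}\mathcal A$.

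\step{Step 1: the valuations.} Fix $u$. The elements $y_1,\dots,y_k$, the $z_{uj}$, and the $z_{u'j}$ with $u'\ne u$ and $j\ge2$ are coordinates on $\operatorname{Spec}\mathcal A$. Let $\nu_u$ be the monomial valuation with weight $1$ on $y_u$, weight $w_j$ on $z_{uj}$, and weight $0$ on the other coordinates. Write $\deg W=\sum_u\nu_u(W)$.

Let $\mathcal R$ be the ring of $f\in\mathcal A$ such that $\ln|f(P)|\le o(\ell)$ at every archimedean place. It is integrally closed in $\mathcal K$. We claim that
\begin{equation}\label{neg}
\deg W\le0\quad\text{for every finite-dimensional }W\subset\mathcal R .
\end{equation}
For $f\in\mathcal A$ and an absolute value extending $|\ |_{p_u}$, (\ref{dig}) gives $\ln|f(P)|\le-\nu_u(f)\ell+o(\ell)$. Work over a large enough number field, and let $S$ consist of the places above $\infty,p_1,\dots,p_k$. For suitable bases $\mathcal B_v$ of $W$, we get
$$\sum_{v\in S}\sum_{f\in\mathcal B_v}\ln|f(P)|_v\le-\ell\deg W+o(\ell).$$
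Moreover $\sum_{v\notin S}\ln\|W(P)\|_v\le O(1)$ and ${\rm h}_W(P)=O(\ell)$. If $\deg W>0$, the subspace theorem (the product formula if $\dim W=1$) puts the points $P$ in a proper closed subset. This proves (\ref{neg}).

\step{Step 2: linear systems.} Let $e\ge w_{n+1}$ be a common multiple of the $w_{j+1}-w_j$, and put $f_u=y_u^{-e}$. Let $M_u$ be the span of the functions
$$1,\qquad f_u,\qquad f_uy_{u'},\qquad f_uz_{u'j},\qquad\bigl(z_{uj}\,y_u^{-w_{j+1}}\bigr)^{e/(w_{j+1}-w_j)},$$
for all $u'$ and $j$. By (\ref{dig}), $M_u\subset\mathcal R$. The ratios of elements of $M_u$ generate $\mathcal K$. For $g\in M_u$ and every $u'$, we have $\nu_{u'}(g/f_u)\ge0$. The residue of $g/f_u$ at $\nu_{u'}$ is nonconstant for $g$ outside a proper subspace, as $g=f_uy_{u''}$ with $u''\ne u'$ shows.

Let $\nu$ be any real valuation of $\mathcal K/\Qb$, and put $\mu_u=-\min_{g\in M_u}\nu(g)\ge0$. The last generators of $M_u$ give
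$$\nu(z_{uj})\ge\frac{w_{j+1}}e\Bigl(-\nu(f_u)-\frac{\mu_u}{k+1}\Bigr).$$
If the bracket is positive, then $\nu(t-u)>0$. Hence
\begin{equation}\label{dom}
-\nu(f_u)\le\frac{\mu_u}{k+1}\quad\text{for all $u$ with at most one exception.}
\end{equation}

\step{Step 3: a Galois cover.} Let $J$ be a large integer. For each $u$, choose $J$ elements $g\in M_u$ such that any $\dim M_u$ of them form a basis. Let $\mathcal L$ be the splitting field over $\mathcal K$ of the $kJ$ polynomials
\begin{equation}\label{pol}
\Theta^k+g\,\Theta^{k-1}+f_u^k .
\end{equation}
We can arrange that each $\nu_{u'}$ has a unique extension to $\mathcal L$, as follows.

The element $\vartheta=\Theta/f_u$ is a root of $\vartheta^k+\gamma\vartheta^{k-1}+1$, with $\gamma=g/f_u$. Let $N$ be the degree of the splitting field of this polynomial over $\Qb(\gamma)$, for $\gamma$ transcendental. Then $[\mathcal L:\mathcal K]\le N^{kJ}$.

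Choose the elements $g$ one at a time, with nonconstant residues $\bar\gamma$. Let $F$ be the field generated over the residue field of $\nu_{u'}$ by the roots of the reduced polynomials already chosen. The algebraic closure of $\Qb(\bar\gamma)$ in $F$ defines a finite cover of the line. Replacing $g$ by $g+cf_u$ translates the branch points of the new splitting field. For all but finitely many $c\in\Qb$, the two covers have no common branch point in $\mathbb A^1$. Their intersection is then unramified over $\mathbb A^1$, hence trivial. So the new roots generate an extension of $F$ of degree $N$.

A general $c$ works for all $u'$ and preserves the linear independence conditions. In the end, every extension of $\nu_{u'}$ to $\mathcal L$ has residue degree at least $N^{kJ}$. The extension is therefore unique, and we keep the notation $\nu_{u'}$ for it.

\step{Step 4: the divisors.} For each of the $r=k^2J$ roots $\Theta$ of the polynomials (\ref{pol}), put $U_\Theta=\Qb+\Theta^{k^2}M_u$. Let $X$ be a normal projective model of $\mathcal L$ on which every $U_\Theta$ defines a morphism. Let $D_\Theta$ be the pull-back of the hyperplane defined by $1\in U_\Theta$. It is effective and free. It is big because the ratios of $M_u$ generate $\mathcal K$. The centre of a valuation $\nu$ lies on $D_\Theta$ exactly when $\nu$ is negative somewhere on $U_\Theta$. In particular $\nu_u$ is centred outside $Y$, since $\nu_u(\Theta)=-e$ for the roots of index $u$.

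Take a point of $X$ and a divisorial valuation $\nu$ centred at it. Let $s=\max\dim M_u$, and let $u$ satisfy the inequality in (\ref{dom}). All but at most $s$ of the chosen $g\in M_u$ have $\nu(g)=-\mu_u$. Consider such a $g$. If $\mu_u=0$, all the roots of (\ref{pol}) have $\nu\ge0$. If $\mu_u>0$, the Newton polygon shows that $k-1$ of the roots have
$$\nu(\Theta)=\frac{\mu_u+k\,\nu(f_u)}{k-1}\ge\frac{\mu_u}{k^2-1}.$$
In both cases, at most one of the $k$ divisors attached to $g$ contains the point. So the point lies on at most
$$\delta=kJ+(k-1)(J+ks)$$
divisors. For $J$ large, $r/\delta>k/2\sim\sqrt{d/(2\ln d)}$.

\step{Step 5: conclusion.} The $U_\Theta$ define a proper morphism from $Y$ to an affine space. So $\mathcal O(Y)$ is integral over the ring that they generate, and its elements are integral over $\mathcal R$.

We use the following facts on vector spaces with $k$ filtrations in characteristic zero, with slope $\deg/\dim$ (\cite{FW}, \S4). There is a largest subspace of maximal slope, and it is semistable. Tensor products of semistable spaces are semistable, and slopes add. A nonzero quotient of a semistable space has slope at least that of the space.

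Suppose that $\deg W>0$ for some $W\subset\mathcal O(Y)$. Let $\mathcal G=\operatorname{Gal}(\mathcal L/\mathcal K)$, and let $W_0$ be the largest subspace of maximal slope in the sum of the conjugates of $W$. It is semistable of positive slope. It is stable under $\mathcal G$, because $\mathcal G$ fixes each $\nu_u$.

Multiplication followed by the trace gives a linear map $W_0^{\otimes\#\mathcal G}\to\mathcal R$ that does not decrease any $\nu_u$. Its image is nonzero, since it contains the norms of the elements of $W_0$. The image therefore has positive degree, which contradicts (\ref{neg}). $\square$

\begin{thebibliography}{99}
\bibitem{A1} P. Autissier, G\'eom\'etrie, points entiers et courbes enti\`eres, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009), 221--239. Theorem numbers refer to the 2007 preprint arXiv:0709.3416.
\bibitem{A2} P. Autissier, Sur la non-densit\'e des points entiers, Duke Math. J. 158 (2011), 13--27.
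\bibitem{CZ} P. Corvaja, U. Zannier, On integral points on surfaces, Ann. of Math. 160 (2004), 705--726.
\bibitem{EF} J.-H. Evertse, R. Ferretti, A generalization of the Subspace Theorem with polynomials of higher degree, in Diophantine Approximation, Dev. Math. 16, Springer (2008), 175--198.
\bibitem{FW} G. Faltings, G. W\"ustholz, Diophantine approximations on projective spaces, Invent. Math. 116 (1994), 109--138.
\bibitem{HL} G. Heier, A. Levin, On the degeneracy of integral points and entire curves in the complement of nef effective divisors, arXiv:1907.00896.
\bibitem{Laz} R. Lazarsfeld, Positivity in Algebraic Geometry I, Springer (2004).
\bibitem{Lev} A. Levin, Generalizations of Siegel's and Picard's theorems, Ann. of Math. 170 (2009), 609--655.
\bibitem{RV} M. Ru, P. Vojta, A birational Nevanlinna constant and its consequences, Amer. J. Math. 142 (2020), 957--991.
\bibitem{RW} M. Ru, Z. Wang, The Nochka--Cartan theorem for divisors on projective varieties, arXiv:2612.27923.
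\bibitem{V1} P. Vojta, A refinement of Schmidt's subspace theorem, Amer. J. Math. 111 (1989), 489--518.
\bibitem{V3} P. Vojta, Integral points on subvarieties of semiabelian varieties, I, Invent. Math. 126 (1996), 133--181.
\bibitem{V2} P. Vojta, On Cartan's theorem and Cartan's conjecture, Amer. J. Math. 119 (1997), 1--17.
\end{thebibliography}
\end{document}
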